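\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hp}{\mathbb{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Finite number of arcs for quasistatic cracks in dimension 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in dimension 2, the crack of a Francfort-Larsen quasistatic evolution is at every time a locally finite union of Lipschitz arcs inside the body. It was previously known to be closed. The proof combines escaping paths, a blow-up argument at the crack tips, and a quantitative form of the translation argument recently used to solve the Mumford-Shah conjecture.
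\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, let $\partial_D\Omega\subset\partial\Omega$ be relatively open, and let $g\in W^{1,1}(0,T;H^1(\R^2))$ satisfy $|g|\le M$. A pair $(w,\Gamma)$, with $w\in SBV(\Omega)$ and $\Gamma\subset\Omega\cup\partial_D\Omega$ rectifiable, is \emph{admissible at time $t$} if $\Gamma$ contains $J_w\cup\{x\in\partial_D\Omega: w\ne g(t)\}$ up to an $\HH^1$-null set. Its energy is
$$\mathcal E(w,\Gamma)=\int_\Omega|\nabla w|^2\,dx+\HH^1(\Gamma).$$
G. Francfort and J.-J. Marigo \cite{FM} proposed to describe brittle crack growth, here in antiplane shear, by successive minimization. Put $\Gamma_{-1}=\emptyset$ and let $(u_i,\Gamma_i)$, with $|u_i|\le M$, minimize $\mathcal E$ among the pairs that are admissible at time $iT2^{-k}$ and whose crack contains $\Gamma_{i-1}$. Denote by $(u^k(t),\Gamma^k(t))$ the piecewise constant interpolation and by $\mathcal D$ the set of all dyadic times. G. Francfort and C. Larsen showed that this scheme converges.

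\begin{theorem}[\cite{FL}, see also \cite{DFT}]\label{thFL}
The lengths $\HH^1(\Gamma^k(t))$ are bounded by a constant $L$. There are admissible pairs $(u(t),\Gamma(t))$, $0\le t\le T$, with $|u(t)|\le M$, such that:
\begin{enumerate}
\item along a subsequence, $u^k(t)\to u(t)$ in $L^1$ and $\HH^1(\Gamma^k(t))\to\HH^1(\Gamma(t))$ for $t\in\mathcal D$;
\item $\Gamma(t)$ is the union of the interior and boundary jump sets of $u(s)$, for $s\in\mathcal D$, $s\le t$;
\item $(u(t),\Gamma(t))$ minimizes $\mathcal E$ among admissible pairs whose crack contains $\Gamma(t)$, and among all admissible pairs if $t=0$;
\item $\mathcal E(u(t),\Gamma(t))$ is absolutely continuous, with derivative $2\int_\Omega\nabla u(t)\cdot\nabla\dot g(t)$.
\end{enumerate}
\end{theorem}

The purpose of the model is to predict the crack path, but this theorem only produces a rectifiable set. The following question has thus remained open.

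\begin{question}
Is $\Gamma(t)$ locally made of finitely many curves? Does it at least have locally finitely many connected components?
\end{question}

Such properties are usually imposed on the admissible cracks. G. Dal Maso and R. Toader \cite{DT} prescribe a bound on the number of components, a similar bound is used in \cite{CGP}, and $C^{1,1}$ paths are assumed in \cite{LT}. Without any constraint, the best result we know is due to J.-F. Babadjian and A. Giacomini \cite{BG}, who obtained closed cracks with a density lower bound. At $t=0$ the question is a form of the Mumford-Shah conjecture, recently solved by F. Deangelis \cite{De} (see also \cite{OA}). That result describes one step of the scheme away from the previous crack. It gives no information where the new crack meets the old one, and this is where all the growth takes place when a tip advances continuously.

We answer the question positively.

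\begin{theorem}\label{main}
Let $(u(t),\Gamma(t))$ be any evolution given by Theorem \ref{thFL}. For every $t\in[0,T]$, the set $\Gamma(t)\cap\Omega$ coincides up to an $\HH^1$-null set with a relatively closed set $K(t)$ having the following property. For every $x\in K(t)$ and every small $r$, the set $K(t)\cap\overline B(x,r)$ is a finite union of arcs from $x$ to $\partial B(x,r)$. These arcs meet only at $x$, and each one is a Lipschitz graph. Moreover, $u(t)$ has a limit at $x$ in each of the sectors between them.
\end{theorem}

A related work is the note \cite{LL} of C. Labourie and A. Lemenant on the number of traces of Mumford-Shah minimizers, which builds on \cite{BD,Da} and was followed by \cite{LLL} for the Griffith energy. There, \emph{escaping paths}, which move away from the singular set at a linear rate, guarantee that components are not lost in a blow-up. A rigidity theorem for the limit then restricts the original configuration.

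Parts of our proof resemble this plan. Our estimates do not depend on the time step. Section \ref{sComp} shows that all components of the crack are macroscopic, so that they persist in blow-ups. In Section \ref{sEsc} we find that a new arc is an escaping path from the old crack. In Section \ref{sTip} we classify the blow-ups at new tips, and we rule out spirals by following an escaping path in front of the tip. Section \ref{sArc} concludes that a small increment with a tip must start exactly at the previous tip. The limit $k\to\infty$ is taken in Section \ref{sMain}.

The first of these steps has a quantitative consequence, which we state separately.

\begin{theorem}\label{main1}
If $x\in K(t)$ and $d=\dist(x,\partial\Omega)$, the connected component of $K(t)$ containing $x$ has diameter at least $c\min(d,d^{4/3}M^{-2/3})$, where $c>0$ is universal.
\end{theorem}

Several questions are left open. We say nothing at $\partial\Omega$, nor about evolutions that are not limits of the scheme. We do not claim that finitely many $C^1$ arcs suffice, because each of the possibly infinitely many jumps in time may leave a kink. Finally, harmonicity is essential in Sections \ref{sComp} and \ref{sTip}, so that plane elasticity would require other ideas.

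\section{Increments and known facts}

An \emph{increment} is a triple $(u,K^-,K)$ with the following properties. The sets $K^-\subset K$ are relatively closed in $\Omega$ and rectifiable, with $\HH^1(K)\le L$. The \emph{new crack} $N=K\setminus K^-$ has positive length near each of its points. The function $u\in H^1(\Omega\setminus K)$ satisfies $|u|\le M$. Finally, $(u,K)$ minimizes $\mathcal E$ among the pairs $(u',K')$, with $K'\supset K^-$ relatively closed and $u'\in H^1(\Omega\setminus K')$, that agree with it outside a compact subset of $\Omega$.

By induction and the closedness theorem of \cite{DGCL}, applied in $\Omega\setminus K_{i-1}$, each $\Gamma_i\cap\Omega$ has a closed representative $K_i$ such that $(u_i,K_{i-1},K_i)$ is an increment. We write $N_i=K_i\setminus K_{i-1}$. To rescale means to replace $u$ by $r^{-1/2}u(x+r\,\cdot)$.

Adding a circle, erasing $N$ inside and setting $u=0$ there, we get
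\begin{equation}\label{upper}
\int_{B(x,r)}|\nabla u|^2+\HH^1(N\cap B(x,r))\le2\pi r\qquad\text{if }B(x,r)\subset\Omega .
\end{equation}
In a disc $B\Subset\Omega$, the field $\nabla u$ is divergence free. Hence there is a conjugate function $v\in H^1(B)$, such that $f=u+iv$ is holomorphic off $K$. It is constant quasi-everywhere on each continuum contained in $K\cap B$. This only requires that $u$ minimizes the Dirichlet integral for the given crack \cite[Section 4]{DT}. By \eqref{upper} and Morrey's lemma, $v$ is locally $C^{0,1/2}$ with a universal constant.

In $\Omega\setminus K^-$, the pair $(u,N)$ is a Mumford-Shah minimizer. We use three facts about it.

\smallskip
(F1) \emph{$N$ is a locally finite graph in $\Omega\setminus K^-$. Its vertices are tips and triple junctions. Its edges are smooth, and $C^1$ up to the vertices} \cite{De}. \emph{At a tip $y$ the blow-up is the cracktip} \cite{DLF}, \emph{so that, after a rotation,}
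\begin{equation}\label{tip}
f(y+re^{i\theta})=f(y)\pm\sqrt{2r/\pi}\,e^{i\theta/2}+o(\sqrt r).
\end{equation}
The error is uniform up to the two sides of the edge. To see this, integrate the bound $|\nabla u|\le C\dist(\cdot,K)^{-1/2}$ along escaping paths, as in \cite{LL}.

(F2) \emph{If $x\in N$, $B(x,t)\subset\Omega\setminus K^-$, and $N\cap B(x,t)$ is within Hausdorff distance $\varepsilon t$ of a diameter, then the angle between this diameter and the tangent at $x$ tends to $0$ with $\varepsilon$, uniformly} \cite{DLF}.

(F3) \emph{If $x\in N$, $B(x,t)\subset\Omega\setminus K^-$ contains no triple junction, and $\int_{B(x,t)}|\nabla u|^2\le\varepsilon_0t$, then the curvature satisfies $|\kappa(x)|\le Ct^{-2}\int_{B(x,t)}|\nabla u|^2$.} Here $\varepsilon_0$ and $C$ are universal. Indeed, by compactness and $\varepsilon$-regularity \cite{Da,DLF}, $N\cap B(x,ct)$ is a $C^{1,\alpha}$ graph with uniform bounds. Its curvature is the jump of $|\nabla u|^2$, which is controlled by Schauder estimates.
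\smallskip

The next statement expresses minimality in terms of $v$.

\begin{proposition}\label{dual}
Let $Z\subset B$ be a rectifiable arc starting at $y\in K$, and assume $v(y)=0$. There is $\psi\in H^1(B)$ with $\int_B|\nabla\psi|^2\le\HH^1(Z)$ such that $\psi=v$ quasi-everywhere on each continuum of $(K\cup Z)\cap B$ that contains $y$.
\end{proposition}

\begin{proof}
Let $u_Z$ minimize the Dirichlet integral in $B$ with crack $K\cup Z$ and the boundary values of $u$. By orthogonality and minimality,
$$\|\nabla(u-u_Z)\|_2^2=\|\nabla u\|_2^2-\|\nabla u_Z\|_2^2\le\HH^1(Z).$$
Take $\psi=v-v_Z$, where $v_Z$ is the conjugate of $u_Z$ that vanishes on $Z$.
\end{proof}

We also recall Bonnet's monotonicity argument. It was applied to non-smooth cracks in \cite{CL}.

\begin{proposition}[\cite{Bo}]\label{mono}
Let $w\in H^1(B(0,r))$ be continuous, and harmonic in $\{w\ne0\}$. Let $\beta\ge1$. Assume that $\{w=0\}$ meets every circle $\partial B(0,t)$, $t<r$, and cuts it into arcs of angle at most $2\pi/\beta$. Then $t^{-\beta}\int_{B(0,t)}|\nabla w|^2$ is nondecreasing, and so is
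$$m_w(t)=\Big(\frac1t\int_0^{2\pi}w(te^{i\theta})^2\,d\theta\Big)^{1/2}.$$
If $m_w$ is a positive constant, then $w=A\sqrt t\sin(\theta/2)$ after a rotation, and $m_w=|A|\sqrt\pi$.
\end{proposition}

\begin{proof}
Let $E(t)=\int_{B(0,t)}|\nabla w|^2$. For almost every $t$, Wirtinger's inequality on $\partial B(0,t)$ gives
$$E(t)=\int_{\partial B(0,t)}w\,\partial_rw\le\frac{2t}\beta\|\partial_\tau w\|_2\|\partial_rw\|_2\le\frac t\beta E'(t).$$
Moreover $m_w(t)^2=\frac2t\int_0^tE(s)s^{-1}ds$. If $m_w$ is constant, so is $E(t)/t$, and equality holds above with $\beta=1$. Then $\partial_rw=w/(2t)$, and $w$ is extremal for Wirtinger's inequality.
\end{proof}

\section{Absence of small components}\label{sComp}

The idea of adding the second variations for two orthogonal translations of an isolated piece of crack comes from \cite{De}. There it is applied to a global minimizer and followed by unique continuation. We have no compactness for the old crack, so we conclude differently, by comparing a dilation of the piece with its removal. The resulting constants do not depend on $K^-$.

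\begin{proposition}\label{small}
Let $(u,K^-,K)$ be an increment, $x\in\Omega$ and $d=\dist(x,\partial\Omega)$. If $S\subset N\cap B(x,r)$ is nonempty, compact and relatively open in $K$, then $r\ge c_0\min(d,d^{4/3}M^{-2/3})$, where $c_0\in(0,1/32)$ is universal.
\end{proposition}

\begin{proof}
Rescale $B(x,d/2)$ to the unit disc $B$, keeping the names $r$ and $M$ for the rescaled quantities. We may assume $r<1/16$, and we must show that $r^2+Mr^{3/2}\ge c$. Put $\ell=\HH^1(S)\in(0,2\pi r]$.

\medskip
\emph{Step 1. Splitting of $u$.} Take $\chi\in C_c^\infty(B(0,2r))$ equal to $1$ near $S$ and to $0$ near $K\setminus S$. Write $\chi u=u_1+p$, where $p\in H^1_0(B)$ and $\nabla u_1$ is orthogonal to the gradients of $H_0^1(B)$. Then $u_1\in H^1(B\setminus S)$ vanishes on $\partial B$ and has the same jump as $u$ on $S$. The function $u_2=u-u_1$ has no jump on $S$, and $\nabla u_2$ is also orthogonal to the gradients of $H^1_0(B)$. In particular, $u_2$ is harmonic near $\operatorname{supp}\chi$.

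Let $A=\|\nabla u_1\|_2$. Since $u_1$ is an admissible variation of $u$, we have $\int\nabla u\cdot\nabla u_1=0$. Hence $\|\nabla u_2\|_2^2=\|\nabla u\|_2^2+A^2$, and the competitor $(u_2,K\setminus S)$ gives
\begin{equation}\label{remove}
\ell\le A^2 .
\end{equation}
In the annulus $r<|x|<1$, the function $u_1$ is harmonic and has zero flux. Its Fourier expansion yields
\begin{equation}\label{far}
\int_{|x|>1/4}|\nabla u_1|^2\le Cr^2A^2,\qquad|u_1|\le CA\ \text{ for }|x|\ge2r .
\end{equation}
Let $\xi$ be a standard cut-off between $B(0,2r)$ and $B(0,3r)$. The jump of $u_1$ is at most $2M$, so the embedding $BV(\R^2)\subset L^2$ gives $\|\xi u_1\|_2\le C(rA+M\ell)$. Therefore
\begin{equation}\label{X}
X:=\Big(\sum_{j=1}^2\|\nabla(x_j\xi u_1)\|_2^2\Big)^{1/2}\le C(rA+M\ell).
\end{equation}

\medskip
\emph{Step 2. Moving $S$.} For $h$ harmonic near $\operatorname{supp}\chi$, put $\langle h,w\rangle=\int\nabla h\cdot\nabla(\chi w)$. Note that $\langle u_2,u_1\rangle=\int\nabla u_2\cdot\nabla u_1=-A^2$. For $(a,b)\in\R\times\R^2$ near $(1,0)$, let
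$$\Phi(x)=x+\vartheta(x)\big((a-1)x+b\big),$$
where $\vartheta\in C_c^\infty(B)$ is fixed and equal to $1$ on $B(0,1/4)$.

Let $w=u_1+\varphi$, with $\varphi\in H^1(B\setminus S)$ supported in $B(0,1/4)$. We use the competitor $u_2+w\circ\Phi^{-1}$, with crack $(K\setminus S)\cup\Phi(S)$. The function $((1-\chi)w)\circ\Phi^{-1}$ belongs to $H_0^1(B)$, and $\Phi$ is conformal in $B(0,1/4)$. Up to a constant, the energy of the competitor is thus
$$F(a,b,w)=\|\nabla w\|_2^2+G(a,b)+2\langle u_2(a\,\cdot+b),w\rangle+a\ell .$$
Here $G$ is the change in the Dirichlet integral of $u_1$ outside $B(0,1/4)$. By \eqref{far}, its first and second derivatives are $O(r^2A^2)$. The function $F$ has a local minimum at $(1,0,u_1)$.

\medskip
\emph{Step 3. Translations.} Put $Y=\sum_j\langle\partial_ju_2,x_ju_1\rangle$ and fix $\mu\in\R$. The coefficient of $t^2$ in $F(1,te_j,u_1-t\mu x_j\xi u_1)$ is nonnegative. When we sum over $j=1,2$, the terms $\langle\partial_j^2u_2,u_1\rangle$ cancel, and we obtain
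$$\mu^2X^2-2\mu Y+Cr^2A^2\ge0 .$$
As $\mu$ is arbitrary, $|Y|\le CrAX$.

\medskip
\emph{Step 4. Dilation.} Since $\Delta u_2=0$, expanding the gradients gives
$$\langle x\cdot\nabla u_2,u_1\rangle=\langle u_2,u_1\rangle+Y=-A^2+Y.$$
The equation $\partial_aF=0$ therefore reads $2A^2-\ell=2Y+O(r^2A^2)$. By \eqref{remove} we have $\ell\le A\sqrt{2\pi r}$, and with \eqref{X} we conclude that
$$A^2\le2A^2-\ell\le Cr^2A^2+CrAM\ell\le C(r^2+Mr^{3/2})A^2.\qedhere$$
\end{proof}

From now on we put
$$R(x)=\tfrac12c_0\min(d,d^{4/3}M^{-2/3}),\qquad B_x=\overline B(x,R(x)),$$
and we consider the following property of a closed set $K$:
\begin{equation}\tag{P}\label{P}
\text{for every $x\in\Omega$, every component of $K\cap B_x$ meets $\partial B_x$.}
\end{equation}

If $K^-$ satisfies \eqref{P}, so does $K$. Indeed, a component of $K\cap B_x$ that misses $\partial B_x$ lies in a relatively open and closed subset $S$ that also misses $\partial B_x$. This set cannot meet $K^-$, which contradicts Proposition \ref{small}. By induction, \emph{all the sets $K_i$ satisfy} \eqref{P}.

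Property \eqref{P} passes to closed discs contained in $B_x$, and to local Hausdorff limits. It implies that at most $n(x):=2L/R(x)$ components of $K\cap B_x$ meet $\frac12B_x$. These components have finite length, so they are arcwise connected.

In the rest of the paper, $K^-$ and $K$ always satisfy \eqref{P}. Constants may depend on $\Omega$, $L$, $M$ and on the location, uniformly on compact subsets of $\Omega$. They never depend on the increment.

\section{Loops and escaping paths}\label{sEsc}

A new arc cannot belong to a loop, or to a loop that is almost closed. We close the loop and open a hole in it, as is done for the John condition in \cite{BD,Da}. The additional difficulty is that the old crack cannot be erased. We write $\gamma^\circ$ for an arc $\gamma$ without its endpoints.

\begin{proposition}\label{loop}
Let $\gamma\subset\frac14B_x$ be an arc with $\gamma^\circ\subset N$, and let $Z\subset B_x$ be a union of at most two segments. If the endpoints of $\gamma$ are joined by a path in $\big((K\setminus\gamma^\circ)\cup Z\big)\cap B_x$, then $\HH^1(Z)\ge c\diam\gamma$.
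\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $n(x)\le n$, rescaled so that $\diam\gamma_k=1$ and $\HH^1(Z_k)\to0$.

\medskip
\emph{Step 1. Reduction to a flat situation.} Replace $\gamma_k$ by a compact subarc of $\gamma_k^\circ\setminus Z_k$ of diameter at least $1/10$. This subarc is part of a Jordan curve contained in $K_k\cup Z_k$. Let $U_k$ be the inside of that curve.

By \eqref{upper}, along a subsequence, the constant speed parametrizations of $\gamma_k$ converge to a nonconstant Lipschitz curve $\sigma$. Likewise, the measures $\mu_k=|\nabla u_k|^2dx+\HH^1|_{N_k}$ converge to a measure $\mu$ with $\mu(B(z,r))\le2\pi r$. At $\HH^1$-almost every point of the image of $\sigma$, the part of $\mu$ outside this image has density zero. The part on the image is at most $C\HH^1$. Hence there is $t_0$, with $\sigma'(t_0)\ne0$, such that all blow-ups of $\mu$ at $\sigma(t_0)$ are carried by $\R\sigma'(t_0)$.

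We zoom in at this point and take a diagonal sequence. Passing again to subarcs, we may assume that $\gamma_k$ crosses $Q=(-1,1)^2$ from left to right inside $\{|x_2|\le h_k\}$, and that
\begin{equation}\label{off}
h_k\to0,\qquad\HH^1(Z_k)\to0,\qquad\mu_k(Q\cap\{|x_2|\ge h_k\})\to0 .
\end{equation}
We may also assume that $U_k$ lies along the lower side of $\gamma_k$. Let $Q_k^+$ be the upper component of $Q\setminus\gamma_k$. The components $F^1_k,\dots,F^n_k$ of the old crack that meet $\frac12B_x$ converge to closed sets $F^l$, possibly empty. Let $P^l$ be the set of points of $(-1,1)\times\{0\}$ that lie in the closure of $F^l\cap\{x_2>0\}$.

\medskip
\emph{Step 2. Some $P^l$ contains three points.} Let $d$ be their minimal distance and fix $h\ll d$. For large $k$, near these points, three vertical segments of length at most $h$ join the upper side of $\gamma_k$ to $F^l_k$. We can arrange that they meet these two sets only at their endpoints. Together with a subarc of $\gamma_k$ and a tree in $F_k^l$, they form a theta-shaped graph.

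The two faces of this graph adjacent to the middle segment are distinct, so one of them, $V$, is bounded. It lies along the upper side of a subarc $\gamma'\subset\gamma_k$ of length at least $d/2$. Add $Z_k$ and the three segments to the crack, and set $u=0$ in $U_k\cup V$. We can then erase $\gamma'$, except for finitely many points. Minimality gives $d/2\le3h+o(1)$, a contradiction.

\medskip
\emph{Step 3. All the sets $P^l$ are finite.} There is a closed disc in $Q$, centered on the axis and of radius $2s$, that misses every $F^l\cap\{x_2>0\}$. Fix $h\ll s$. By \eqref{off}, for large $k$ there is a concentric disc $D_k$, of radius between $s$ and $2s$, such that $\Lambda_k=\partial D_k\cap\{x_2\ge h\}$ misses $K_k$ and $\int_{\Lambda_k}|\nabla u_k|^2\to0$. The restriction of $u_k$ to $\Lambda_k$ then has an extension $\tilde u_k\in H^1_{loc}(\R^2)$ with $\int|\nabla\tilde u_k|^2\to0$.

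Add $Z_k$ and $\partial D_k\cap\{|x_2|\le h\}$ to the crack, and replace $u_k$ by $\tilde u_k$ in $U_k\cup(D_k\cap Q_k^+)$. We can now erase a subarc of $\gamma_k\cap D_k$ of length $s$. This gives $s\le8h+o(1)$, again a contradiction.
\end{proof}

With $Z=\emptyset$, we see that no Jordan curve in $K\cap B_x$ meets $N$ in the interior of $\frac14B_x$. We refer to this as the \emph{absence of loops}.

\begin{proposition}\label{escape}
Let $a\in K^-$ and $0<s\le R(a)/10$. Assume that $K^-\cap\overline B(a,2s)$ lies in one component of $K^-\cap B_a$, that $N$ meets $\partial B(a,s)$, and that $N$ has no triple junction in $B(a,2s)$. Assume also that each $x\in N\cap\overline B(a,s)$ is joined to $a$ by an arc $\gamma_x\subset\frac14B_a$ with $\gamma_x^\circ\subset N$. Then, for these points $x$,
\begin{equation}\label{esc}
\dist(x,K^-)\ge c\diam\gamma_x.
\end{equation}
Moreover, for some $\alpha>0$ and all $t\le cs$,
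$$\int_{N\cap B(a,t)}|\kappa|\,d\HH^1\le C(t/s)^\alpha .$$
\end{proposition}

Since $\HH^1(\gamma_x)\le2\pi\diam\gamma_x$ by \eqref{upper}, inequality \eqref{esc} says that a new arc is an escaping path from $K^-$.

\begin{proof}
Apply Proposition \ref{loop}, with $Z$ the segment from $x$ to a nearest point of $K^-$. This proves \eqref{esc}.

For $t<s$, the circle $\partial B(a,t)$ contains a point of $K^-$ and a point of $N$, and they are at least $ct$ apart. Since $v-v(a)$ vanishes on $K\cap B(a,s)$, Proposition \ref{mono} applies with some $\beta=1+\alpha>1$. Thus $\int_{B(a,t)}|\nabla u|^2\le2\pi t(t/s)^\alpha$. If $x\in N$ and $|x-a|=t\le cs$, we can use (F3) in $B(x,ct)$, and we find $|\kappa(x)|\le Ct^{-1}(t/s)^\alpha$. It remains to sum over dyadic annuli, using \eqref{upper}.
\end{proof}

\section{Blow-up and direction at a tip}\label{sTip}

We begin with a computation in the upper half-plane $\Hp$. The function $\Psi_h(\zeta)=\operatorname{Im}(\zeta-\sqrt{\zeta^2+h^2})$ is harmonic off $[0,ih]$. It vanishes on $\R$ and equals $\operatorname{Im}\zeta$ on $[0,ih]$. For $\psi$ with finite Dirichlet integral, Green's formula gives
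\begin{equation}\label{green}
\int_{\Hp}\nabla\psi\cdot\nabla\Psi_h=\int_0^h\frac{2s\,\psi(is)}{\sqrt{h^2-s^2}}\,ds-\int_\R\psi(\xi)\Big(1-\frac{|\xi|}{\sqrt{\xi^2+h^2}}\Big)d\xi .
\end{equation}
In particular $\|\nabla\Psi_h\|_2^2=\pi h^2/2$.

The following statement concerns the whole crack, old and new, however short the new edge may be.

\begin{proposition}\label{flat}
For every $\varepsilon>0$ there is $r_1>0$ such that, if $y$ is a tip of $N$ and $r\le r_1$, then $K\cap B(y,r)$ lies within distance $\varepsilon r$ of a half-line starting at $y$.
\end{proposition}

\begin{proof}
We take $y=0$, $v(0)=0$, and write $R=R(y)$.

\medskip
\emph{Step 1. Values of $v$ on the crack.} Let $F_0$ be the component of $K\cap B_y$ that contains $0$. Let $F$ be another component, at distance $\rho\le R/2$ from $0$, and let $q$ be the value of $v$ on $F$. Apply Proposition \ref{dual} to a shortest segment from $0$ to $F$. Each circle of radius $t\in(\rho,R)$ meets $F_0$, where $\psi=0$, and $F$, where $\psi=q$. Integrating $|\partial_\tau\psi|^2$ over these circles, we get
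\begin{equation}\label{flux}
q^2\log(R/\rho)\le C\rho .
\end{equation}

\medskip
\emph{Step 2. Lower bound at all scales.} Let $0<\rho_1\le\rho_2\le\dots$ be the distances to these components. There are at most $n$ of them. By \eqref{tip}, $m_v(0+)=\sqrt2$. By Proposition \ref{mono}, $m_v$ is nondecreasing up to $\rho_1$. Let $q_j$ be the maximum of $|v|$ on the first $j$ components. Then $w=(|v|-q_j)^+$ satisfies the assumptions of Proposition \ref{mono}, with $\beta=1$, up to the radius $\rho_{j+1}$ (or $R/2$ for the last index). For $t$ between $\rho_j$ and that radius,
$$m_v(t)\ge m_w(t)\ge m_w(\rho_j)\ge m_v(\rho_j)-Cq_j\rho_j^{-1/2}.$$
Together with \eqref{flux}, this gives
\begin{equation}\label{lower}
m_v(t)\ge\sqrt2-Cn\big(\log(R/t)\big)^{-1/2}\qquad\text{for }t\le R/2 .
\end{equation}

\medskip
\emph{Step 3. Classification of the limits.} Consider any sequence of increments, rescaled by factors $r_k\to0$ at tips that stay in a compact set. Along a subsequence, the cracks converge to a closed set $K_\infty$, and the conjugates converge locally uniformly and weakly in $H^1_{loc}$ to a function $v_\infty$, harmonic off $K_\infty$. By \eqref{P}, $K_\infty$ meets every circle centered at $0$. By \eqref{flux}, $v_\infty=0$ on $K_\infty$. Hence $m_{v_\infty}$ is nondecreasing. It is bounded by the H\"older estimate, and it is at least $\sqrt2$ by \eqref{lower}.

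It suffices to prove that its limit $m_\infty$ at infinity is at most $\sqrt2$. Indeed, $m_{v_\infty}$ is then constant, and $K_\infty\subset\{v_\infty=0\}$ is a half-line.

By a diagonal argument, a blow-down of $v_\infty$ is a limit of the same kind. We may therefore assume that $v_\infty=A\sqrt t\sin(\theta/2)$, with $|A|\sqrt\pi=m_\infty$. Apply Proposition \ref{dual} with $Z=[-1,0]\times\{0\}$. The functions $\psi_k$ obtained in this way satisfy $\int|\nabla\psi_k|^2\le1$. On almost every circle they vanish at a point, whose distance to the positive axis tends to $0$ locally uniformly. A weak limit $\psi$ thus vanishes on that axis, and it equals $v_\infty$ on $Z$. In the variable $\zeta=\sqrt z\in\Hp$, we have $\psi=0$ on $\R$ and $\psi(is)=As$ for $s\le1$. Now \eqref{green} with $h=1$ and the Cauchy-Schwarz inequality give $\pi A^2/2\le\int|\nabla\psi|^2\le1$, as required.
\end{proof}

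It follows that \emph{the tips of $N$ are separated}, uniformly on compact sets. Suppose that two tips $y,y'$ were at a small distance $d$, and use Proposition \ref{flat} at both, with $r=20d$. The two half-lines are almost parallel and equally oriented, because $K$ has a point at distance $10d$ from $y$. But one is almost directed by $y'-y$ and the other by $y-y'$.

\begin{proposition}\label{graph}
Near every point of $\Omega$, the set $\overline N$ is a finite union of $C^1$ arcs, which meet each other and $K^-$ only at their endpoints.
\end{proposition}

\begin{proof}
By (F1) we only need to consider $x\in K^-$. Choose a small disc $B$ centered at $x$ such that $\overline B$ contains no tip, $K^-\cap\overline B$ lies in one component of $K^-\cap B_x$, and $K\cap\partial B$ is finite. By the absence of loops, the components of $N\cap B$ are trees. They have finite length and no tips, so each of their ends converges to a point of $K^-$ or of $N\cap\partial B$.

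By the absence of loops again, each tree has at most one end on $K^-$. There are finitely many ends on $N\cap\partial B$ in total, and each tree has at least two ends. So there are finitely many trees, each with finitely many edges. By Proposition \ref{escape}, an edge has finite total curvature near an endpoint on $K^-$. It is therefore $C^1$ up to that point.
\end{proof}

The half-line in Proposition \ref{flat} could still turn slowly as $r$ varies. We exclude this by extending the crack along a hyperbolic geodesic. Univalent functions were used by G. Oleaga \cite{Ol} to study the direction of antiplane cracks. We need the following classical facts \cite[Chapter 1]{Po}. If $\phi:\Hp\to D$ is conformal, then
\begin{equation}\label{koebe}
\tfrac12s|\phi'(is)|\le\dist(\phi(is),\partial D)\le2s|\phi'(is)|,\qquad\Big|\frac{is\,\phi''(is)}{\phi'(is)}+1\Big|\le2 .
\end{equation}
The first inequality is an equality only when $D$ is the complement of a half-line pointing directly away from $\phi(is)$. We put $\Sigma_\varepsilon=\{x_1\le\varepsilon,\ |x_2|\le\varepsilon\}$.

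\begin{proposition}\label{cone}
For every $\eta>0$ there is $\varepsilon>0$ with the following property. Assume, after rescaling, that $0$ is a tip of $N$ and $\overline B(0,1)\subset\Omega$. Assume that $K\cap\overline B(0,1)$ is an arc in $\Sigma_\varepsilon$ from $0$ to the unit circle, whose part in $\{x_1\le-1/2\}$ is a graph of slope at most $1/2$ over the $x_1$-axis. Then $\big|x/|x|+e_1\big|\le\eta$ for all points $x\ne0$ of this arc.
\end{proposition}

\begin{proof}
Let $D=B(0,1)\setminus K$, and let $\phi:\Hp\to D$ be conformal with $\phi(0)=0$ and $\phi(i)=1/2$. Each side of the arc has harmonic measure at least $c$ at the point $1/2$. Hence $\phi$ maps an interval $[-c,c]$ into $K$. Normalize $f(0)=0$. By reflection, $f\circ\phi$ is holomorphic in $B(0,c)$, with bounded Dirichlet integral. After changing the sign of $u$ if necessary, $b=(f\circ\phi)'(0)\in[0,C]$ and $v(\phi(is))=bs+O(s^3)$.

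\medskip
\emph{Step 1. Upper bound for $\phi'$.} Put $\lambda(s)=|\phi'(is)|/s$ and $p(s)=is\,\phi''(is)/\phi'(is)$. The last inequality in \eqref{koebe} can be written
\begin{equation}\label{deficit}
|p(s)-1|^2\le4(1-\operatorname{Re}p(s))=-4s\,(\log\lambda)'(s).
\end{equation}
So $\lambda$ is nonincreasing, and $\lambda\ge\lambda(1)\ge1/8$ on $(0,1]$. By \eqref{tip}, $|\phi(is)|=\frac\pi2b^2s^2+o(s^2)$. By \eqref{koebe}, $\lambda(s)\le2|\phi(is)|/s^2$. Therefore $\lambda_0:=\lambda(0+)\le\pi b^2$.

\medskip
\emph{Step 2. Lower bound for $\phi'$.} Apply Proposition \ref{dual} with $Z=\phi([0,ih])$, $h$ small, and insert $\psi\circ\phi$ in \eqref{green}. This function vanishes on $[-c,c]$. By the trace and Poincar\'e inequalities on dyadic half-discs, the last integral in \eqref{green} is $O(h^2\|\nabla\psi\|_2)$. Thus
$$\tfrac\pi2h^2(b-Ch^2)\le\big(\sqrt{\pi/2}\,h+Ch^2\big)\|\nabla\psi\|_2,$$
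and
$$\int_0^h\lambda(s)s\,ds=\HH^1(Z)\ge\tfrac\pi2b^2h^2-Ch^3\ge\tfrac12\lambda_0h^2-Ch^3 .$$
Since $\lambda$ is nonincreasing, we deduce that $\lambda_0-\lambda(s)\le Cs$.

\medskip
\emph{Step 3. Conclusion.} By \eqref{deficit}, $\int_0^h|p-1|^2\,ds/s\le Ch$. Summing over dyadic intervals, we get $\int_0^h|p-1|\,ds/s\le C\sqrt h$. Now $(p-1)/s$ is the derivative of $\log(\phi'(is)/s)$. So there is a unit vector $e$ such that
$$\phi(is)=\tfrac12\lambda_0s^2\big(e+O(\sqrt s)\big),\qquad\tfrac12s|\phi'(is)|=|\phi(is)|\big(1+O(\sqrt s)\big).$$
The geodesic is thus an escaping path, along which the first inequality in \eqref{koebe} is asymptotically an equality. By compactness of univalent functions, the domains $D/\phi(is)$ converge to $\mathbb C\setminus(-\infty,0]$ in the sense of Carath\'eodory as $s\to0$, uniformly with respect to the data.

Hence there is $t_0=t_0(\eta)$ such that $\big|x/|x|+e\big|\le\eta/3$ for $x\in K$ with $0<|x|\le t_0$. For $|x|\ge t_0$ we have $\big|x/|x|+e_1\big|\le C\varepsilon/t_0$. Comparing the two estimates at $|x|=t_0$ ends the proof.
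\end{proof}

\section{A single arc behind each tip}\label{sArc}

We return to the discrete scheme. A \emph{bridge of step $j$} is an arc whose interior lies in $N_j$ and whose two endpoints lie in $K_{j-1}$.

\begin{proposition}\label{bridges}
Counting all steps together, at most $n(x)^3$ bridges are contained in $\frac14B_x$.
\end{proposition}

\begin{proof}
By Proposition \ref{loop}, a bridge of step $j$ joins two distinct components of $K_{j-1}\cap B_x$, and two bridges cannot join the same pair. So each step has at most $n^2$ bridges.

For a component $F$ of $K_j\cap B_x$ that meets $\frac12B_x$, let $\nu(F)\ge1$ be the largest number of disjoint continua in $F$ joining $\frac12B_x$ to $\partial B_x$. The sum of $\nu(F)-1$ over these components is at most $n$. It is nondecreasing in $j$, and it increases at every step that has a bridge.
\end{proof}

\begin{proposition}\label{arc}
There are a continuous function $\eta:\Omega\to(0,1/100)$ and a $10^{-3}$-Lipschitz function $r:\Omega\to(0,\infty)$, independent of the time step, with the following property. If $y$ is a tip of $N_i$, then $K_i\cap\overline B(y,r(y))$ is a piecewise $C^1$ arc from $\partial B(y,r(y))$ to $y$, whose unit tangent stays within $\eta(y)$ of a fixed unit vector.
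\end{proposition}

\begin{proof}
We choose $\eta$ small compared to the constant of Proposition \ref{loop}, then $\varepsilon$ much smaller, and finally $r\ll R$. We require that Proposition \ref{flat} holds with accuracy $\varepsilon/100$, up to the scale $100r(y)$, for tips in $B(y,100r(y))$, and that $\eta\le2\eta(y)$ in this disc. All these requirements are uniform on compact sets, so such functions exist. Below, $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$, uniformly in the step.

We argue by induction on $i$. Let $y$ be a tip of $N_i$ and write $\eta=\eta(y)$. Rescale and rotate so that $y=0$, $r(y)=1$ and $K_i\cap\overline B(0,40)\subset\Sigma_\varepsilon$. We shall follow the whole history $j\le i$ of the crack in $W=\overline B(0,20)$. Projections are taken on the $x_1$-axis.

\medskip
\emph{Step 1. Three observations.} By \eqref{P}, every point of $K_j\cap W$ is joined in $K_j\cap\Sigma_\varepsilon$ to $\partial B(0,40)$. We call such a path a \emph{tail}.

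(a) Suppose that an arc in $W$ has its interior in $N_j$, and that a path in $K_j\cap\overline B(0,40)$ avoids this interior. Then their projections overlap in an interval of length at most $\delta:=C\varepsilon$. This is Proposition \ref{loop}, applied to a subarc and two vertical segments.

(b) $N_j$ has at most one tip $z$ in $W$, and then $K_j\cap W\subset\{x_1\le z_1+o(1)\}$. Indeed, the tail of $z$ forces the half-line of Proposition \ref{flat} to point to the left.

(c) Let $x$ lie on the edge of $N_j$ ending at $z$, and let $\tau$ be the unit tangent oriented towards $z$. Suppose that $\dist(x',K_{j-1})\ge\theta|x'-z|$ for all $x'$ between $x$ and $z$, that these points lie in $W$, and that $\theta>0$ is fixed. Then
\begin{equation}\label{radial}
\tau(x)=\frac{z-x}{|z-x|}+o(1).
\end{equation}
Up to the sign, this follows from Proposition \ref{flat} at the scale $2|x-z|$, from \eqref{P} and from (F2). The sign is correct near $z$, hence everywhere by continuity.

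\medskip
\emph{Step 2. Growth in front of a line requires a tip.} Call $b\in[-12,-5]$ \emph{good} if it avoids the projections of all the bridges in $W$ whose projection has length at most $\delta$. By Proposition \ref{bridges}, every subinterval of length $1/10$ contains a good number. Put $\Pi_b=W\cap\{x_1\ge b\}$.

Suppose that $b$ is good and that $K_{j-1}\cap\Pi_b$ is empty or connected. Through a point of $N_j\cap\Pi_b$, draw a simple path $\sigma$ in $N_j$. Continue it in both directions until it reaches a tip, $K_{j-1}$ or $\partial W$. We claim that one end of $\sigma$ is a tip.

If not, split $\sigma$ at a rightmost point. Apply (a) to each half, the other path being the other half, followed by a tail in $K_{j-1}$ if it ends on that set. We find that the projection of $\sigma$ has length at most $\delta$. So $\sigma$ is a bridge, and it lies in $\Pi_b$ because $b$ is good. Both its ends are then in $K_{j-1}\cap\Pi_b$, which contradicts the absence of loops.

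By (b), all of $N_j\cap\Pi_b$ is therefore connected within $N_j$ to a single tip $z$. Moreover, $\Pi_b$ contains no triple junction of $N_j$, since through such a point we could draw a path $\sigma$ avoiding $z$.

\medskip
\emph{Step 3. Entrance of the crack.} We show that the following holds for some step $j\le i$ and some good $b$:
\begin{equation}\label{state}
\begin{gathered}
A:=K_j\cap\Pi_b\text{ is a piecewise $C^1$ graph over }[b,b'],\ b'\ge b+0.6;\\
|\tau-e_1|\le5\eta\text{ on }A,\qquad|\tau-e_1|\le\eta\text{ on }A\cap\{x_1>-5\}.
\end{gathered}
\end{equation}
Take a good $b_0\in[-10.1,-10]$, and let $j$ be the first step at which $K_j$ meets $\Pi_{b_0}$. By Step 2 and (b), $N_j$ has a tip $z$ with $z_1\ge b_0-o(1)$.

Suppose first that $z_1\le-5$. Then $j<i$, since $0$ is the only tip of $N_i$ in $W$. By the induction hypothesis, $K_j\cap\overline B(z,r(z))$ is an arc whose tangent is within $2\eta$ of a fixed vector. Here $r(z)\ge0.9$. The arc lies in $\Sigma_\varepsilon$ and, by (b), comes from the left. So its tangent is within $5\eta$ of $e_1$. By (b) again, \eqref{state} holds for any good $b\in[z_1-0.7,z_1-0.6]$.

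Suppose now that $z_1>-5$. Follow the edge from $z$ until it first meets $\{x_1=b_0+1/2\}$, and call this arc $\gamma$. Any other point of $K_j\cap\Pi_{b_0+1}$ would have a tail reaching that line before it meets $\gamma^\circ$, in contradiction with (a). By (c), formula \eqref{radial} holds on $\gamma$. Hence the distance to $z$ is monotone along $\gamma$, and $\tau=e_1+o(1)$ outside $B(z,1/5)$. Proposition \ref{cone} applies in $\overline B(z,1/2)$, and together with \eqref{radial} it gives $\tau=e_1+o(1)$ on all of $\gamma$. So \eqref{state} holds for any good $b\in[-9,-8.9]$.

\medskip
\emph{Step 4. The next edge.} Keep $b$ fixed. Assume that \eqref{state} holds at step $j-1<i$, with graph $A$, and that $N_j$ meets $\Pi_b$. Let $z$ be the tip given by Step 2. By (b) and (a), the edge $\gamma$ ending at $z$ stays in $\{x_1\ge b'-o(1)\}$. By Step 2 it starts at a point $a\in A$, and it contains all of $N_j\cap\Pi_b$. For $x\in\gamma$ we have
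\begin{equation}\label{esc2}
\dist(x,K_{j-1})\ge c\diam\gamma[a,x].
\end{equation}
This follows from Proposition \ref{loop} if a nearest point lies on $A$. Otherwise the distance is at least $1/2$, while $\diam\gamma\le12$. In particular $\diam\gamma\le Cs$, where $s=|z-a|$.

Fix a small $\theta>0$. By \eqref{esc2} and (c), formula \eqref{radial} holds on $\gamma$ after its first exit from $B(a,\theta s)$. Before that exit, the tangent varies by at most $C\theta^\alpha$, by Proposition \ref{escape} with radius $\min(s,1)/10$. Letting $\theta$ tend to $0$ slowly with $\varepsilon$, we obtain \eqref{radial} on all of $\gamma$.

Let $e=(z-a)/s$. We claim that $|e-e_1|\le6\eta$. If $s\ge1/10$, this follows from (b) and from $a,z\in\Sigma_\varepsilon$. If $s<1/10$, take $p\in A$ to the left of $a$ with $|p-a|=3s$. Both $p$ and $a$ are within $o(1)s$ of one half-line starting at $z$. Hence $a-p=3s(e+o(1))$, and the claim follows from \eqref{state}.

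By \eqref{radial} and Proposition \ref{flat}, we now have $|\tau-e_1|\le7\eta$ on the initial part of $\gamma$ of length $s/2$. Suppose that $a$ is not the right endpoint of $A$. For small $t$, the points of $\gamma$ and of $A$ at arclength $t$ after $a$ are then at most $12\eta t$ apart. This contradicts \eqref{esc2}, by the choice of $\eta$. So $\gamma$ starts exactly at the right endpoint of $A$.

\medskip
\emph{Step 5. Conclusion.} The set $A\cup\gamma$ is thus an arc. By \eqref{state} and \eqref{radial}, Proposition \ref{cone} applies in $\overline B(z,1/2)$. As in Step 3, it gives $\tau=e_1+o(1)$ on $\gamma$. This error depends on $\varepsilon$ and not on the number of previous steps. Therefore \eqref{state} holds at step $j$.

By iteration, \eqref{state} holds at step $i$, and the right endpoint of the graph is then $y$. Since $\overline B(0,1)\subset\Pi_b\cap\{x_1>-5\}$, the proposition follows.
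\end{proof}

\section{Proof of main result}\label{sMain}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main1}]
We write $K^k(t)$ for the closed representative of $\Gamma^k(t)\cap\Omega$. We put $\Gamma^-(t)=\bigcup_{s<t}\Gamma(s)$, with $\Gamma^-(0)=\emptyset$, and $\Gamma^+(t)=\bigcap_{s>t}\Gamma(s)$ for $t<T$. In both formulas $s$ runs over $\mathcal D$.

\medskip
\emph{Step 1. Closed representatives.} After extraction, for each $t\in\mathcal D$, the sets $K^k(t)$ converge locally in $\Omega$, in the Hausdorff sense, to a set $K(t)$ satisfying \eqref{P}. By Theorem \ref{thFL} and Ambrosio's lower semicontinuity theorem \cite{AFP}, every weak limit of $\HH^1|_{\Gamma^k(t)}$ dominates $\HH^1|_{\Gamma(t)}$. The two measures have the same mass, so they are equal.

It follows that $\Gamma(t)\cap\Omega$ is essentially contained in $K(t)$. By \eqref{P}, it also follows that $\HH^1(\Gamma(t)\cap B(x,r))\ge r$ for $x\in K(t)$ and $r\le R(x)$. Since $\Gamma(t)$ has density zero at $\HH^1$-almost every point of its complement, $K(t)=\Gamma(t)\cap\Omega$ up to a null set. The same density argument shows that, for every $t$, the sets
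$$K^-(t)=\Omega\cap\overline{\textstyle\bigcup_{s<t}K(s)},\qquad K^+(t)=\textstyle\bigcap_{s>t}K(s)$$
represent $\Gamma^\pm(t)\cap\Omega$. Both satisfy \eqref{P}.

\medskip
\emph{Step 2. Jumps in time are increments.} Let $e(t)=\mathcal E(u(t),\Gamma(t))$. Suppose that $(w,\Gamma)$ is admissible at time $t>0$ and that $\Gamma\supset\Gamma^-(t)$. Then $(w+g(s)-g(t),\Gamma)$ is a competitor at each time $s<t$. By continuity, $e(t)\le\mathcal E(w,\Gamma)$. This inequality also holds at $t=0$, by Theorem \ref{thFL}.

Thus $(u(t),\Gamma(t))$ is minimal among the pairs whose crack contains $\Gamma^-(t)$. By \cite{DGCL}, for every $t$ the set $\Gamma(t)\cap\Omega$ has a closed representative $K(t)$ such that $(u(t),K^-(t),K(t))$ is an increment. In particular $K(t)$ satisfies \eqref{P}, which proves Theorem \ref{main1}.

Next, let $u^+$ be a weak $SBV$ limit of $u(s)$ along a sequence $s\downarrow t$. Its jumps lie in every $\Gamma(s)$ with $s>t$ (see \cite[Section 2]{DFT}). So $(u^+,\Gamma^+(t))$ is admissible at time $t$, and its energy is at most $e(t)$. Hence $(u^+,K^-(t),K^+(t))$ is an increment too. Proposition \ref{graph} applies to both increments.

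\medskip
\emph{Step 3. Only finitely many jumps matter.} Fix $x\in\Omega$, and put $\rho=r(x)$ and $B=B(x,\rho/10)$. In the $k$-th scheme, consider the last step that has a tip in $B(x,\rho/5)$. By Proposition \ref{arc}, the part of the crack in $B$ at that step lies in a single graph $G^k$ of slope at most $1/2$.

Consider a later step that changes the crack in $B$, and follow the new crack in both directions. We find that this step has a bridge in $B(x,\rho/5)$, or else adds a length of at least $\rho/10$. By Proposition \ref{bridges}, there are at most $n(x)^3+10L/\rho$ such steps.

Along a subsequence, $G^k$ converges to a graph $G$ of slope at most $1/2$, the time of the last tip converges to some $t_0$, and the times of the later changes converge to $t_1,\dots,t_m\ge t_0$. If there is no tip, we take $G=\emptyset$ and $t_0=0$. Then $K^-(t)\cap B\subset G$ for $t\le t_0$. After $t_0$, the set $K(t)\cap B$ is constant on each time interval that contains none of the $t_l$.

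For $t\le t_0$, property \eqref{P} shows that $K^-(t)$ is, near $x$, a finite union of subarcs of $G$. For an arbitrary $t$, the set $K(t)\cap B$ is obtained from such a set by finitely many of the increments of Step 2. Near $x$, each of them adds finitely many $C^1$ arcs, which meet each other and the previous crack only at their endpoints. Therefore, if $x\in K(t)$ and $r$ is small, $K(t)\cap\overline B(x,r)$ consists of finitely many graphs of slope at most $1/2$, issuing from $x$ and otherwise disjoint. Each of them meets every circle $\partial B(x,r')$, $r'\le r$, exactly once.

\medskip
\emph{Step 4. Traces.} By \eqref{upper}, for each small $r$ there is $r'\in(r/2,r)$ such that $u(t)$ oscillates by at most $C\sqrt r$ on each arc of $\partial B(x,r')\setminus K(t)$. By truncation and minimality, its oscillation in the corresponding sector is no larger. So $u(t)$ has a limit at $x$ in each sector.
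\end{proof}

\end{document}
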